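\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CT}{CT}

\title{Positivity for Laurent phenomenon algebras\\ with generic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
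\maketitle

\begin{abstract}
We prove the positivity conjecture of Lam and Pylyavskyy for every Laurent phenomenon algebra with generic coefficients. There is no restriction on the rank, the mutation type, or the monomials occurring in the initial exchange polynomials. More generally, positivity holds whenever there is one seed in which each exchange polynomial has all coefficients equal to $1$ and has a Newton polytope whose only lattice points are its vertices. In particular, every square integer matrix with zero diagonal, given principal coefficients, generates a positive cluster structure. The proof expresses each Laurent coefficient as the number of points of a finite scheme.
\end{abstract}

\tableofcontents

\section{Introduction}

A cluster algebra is generated from an initial cluster $\mathbf{x}=\{x_1,\ldots,x_n\}$ by repeatedly applying exchange relations
$$x_kx_k'=F_k(x_1,\ldots,x_n),$$
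where each $F_k$ is a binomial. Fomin and Zelevinsky \cite{FZ} showed that every variable so produced is a Laurent polynomial in every cluster, and conjectured that its coefficients are non-negative. This was proved for surfaces by Musiker, Schiffler and Williams \cite{MSW}, for skew-symmetric exchange matrices by Lee and Schiffler \cite{LS}, and for skew-symmetrizable ones by Gross, Hacking, Keel and Kontsevich \cite{GHKK}. The totally sign-skew-symmetric case is treated by Li and Pan \cite{LiPan}.

Lam and Pylyavskyy \cite{LP} found a mutation rule for arbitrary irreducible polynomials $F_k$ under which the Laurent phenomenon survives. They predicted that, for a suitable initial seed, positivity also survives in these \textit{Laurent phenomenon (LP) algebras}. The prediction has been confirmed for several families, each by a method of its own. Wilson \cite{W} used snake and band graphs to treat the quasi-cluster algebras of non-orientable surfaces \cite{DP,W2}. Burcroff, Lee and Mou \cite{BLM} treated generalised cluster algebras through scattering diagrams. Glew \cite{G} treated the graph LP algebras of \cite{LP2}, and a second proof was given by Glew and Pylyavskyy \cite{GP}.

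In this paper we give one proof which applies to exchange polynomials of any shape. We work over a ring of Laurent polynomials in frozen variables $x_{n+1},\ldots,x_N$. Call a Laurent polynomial in $x_1,\ldots,x_N$ \textit{sparse} if all its non-zero coefficients equal $1$ and every lattice point of its Newton polytope is a vertex.

\medskip
\noindent\textbf{Main Theorem}. \textit{Let $\mathcal{A}$ be an LP algebra over $\ZZ[x_{n+1}^{\pm1},\ldots,x_N^{\pm1}]$ which has a seed whose exchange polynomials are sparse. Then the signs of the cluster variables can be chosen so that each cluster variable is a Laurent polynomial, with non-negative integer coefficients, in each cluster and the frozen variables.}
\medskip

Signs must be chosen because LP mutation is only defined up to units. The hypothesis concerns a single seed, and the other exchange polynomials are usually far from sparse; that they have non-negative coefficients is part of the conclusion. The theorem applies to the following seeds.

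\begin{itemize}
\item \textit{Generic coefficients.} Here $F_k=\sum_{a\in A_k}c_{k,a}x^a$, for arbitrary supports $A_k$ and independent frozen variables $c_{k,a}$.
\item \textit{Principal coefficients.} Here $F_k=y_k\prod_i x_i^{[b_{ik}]_+}+\prod_i x_i^{[-b_{ik}]_+}$, for any integer matrix $B$ with zero diagonal. No relation between $b_{ik}$ and $b_{ki}$ is assumed. Cluster algebras are of this form, as are the LP algebras obtained by folding a quiver along an arrow-reversing involution, which is how quasi-cluster algebras arise \cite{W2}.
\item \textit{Multilinear seeds.} Here each $F_k$ is any sum of distinct square-free monomials. The seeds of graph LP algebras are of this form.
\end{itemize}

By specialising generic coefficients, every choice of positive real coefficients gives a positive cluster structure (Corollary \ref{special}). On the other hand, sparseness cannot be replaced in the Main Theorem by non-negativity of the initial coefficients (Example \ref{negative}).

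The strategy comes from mirror symmetry. An LP algebra has an associated log Calabi--Yau variety, as in Gross, Hacking and Keel \cite{GHK}. Counting discs in this variety gives functions on a mirror, and counting discs in the mirror should give back the cluster variables. The idea of counting such discs naively, through a generic point, and of comparing constant terms with numbers of rational curves, is due to Keel and Yu \cite{KY}. Their theory requires a smooth affine variety. Ours need not be affine, and we have no algebraic model for its mirror, so we work with formal power series and prove the gluing statement we need from scratch. Our way of specifying a function by its tropical values is suggested by the theta reciprocity of Cheung, Magee, Mandel and Muller \cite{CMMM}; see also Fei \cite{Fei}, who constructs bases of upper LP algebras from smallest Newton polytopes. The collision of marked points in Section 5 follows the fusion construction of Beilinson and Drinfeld \cite{BD}. No theorem of these papers is used, and neither is any earlier case of positivity.

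Section 2 recalls LP algebras and attaches a variety to each seed. Section 3 introduces loops over a field of Hahn series and shows how to glue them. In Section 4 we count discs in the variety of a seed, obtaining a power series $W_w$ for each tropical point $w$. In Section 5 we use these series to attach to each cluster variable $f$ and seed $t$ a Laurent polynomial $\vartheta_t(f)$, whose coefficients are cardinalities of finite sets, and we study its behaviour under mutation. In Section 6 we show that $\vartheta_t(f)=f$, which proves the Main Theorem.

\section{Laurent phenomenon algebras}

\subsection{Seeds and mutation}

We follow \cite[Sections 2 and 3]{LP}. Let $S=\ZZ[x_{n+1}^{\pm1},\ldots,x_N^{\pm1}]$ and let $\cF$ be a field of rational functions in $n$ variables over $\Frac S$.

\begin{defn}
A \textbf{\textit{seed}} $t$ consists of free generators $x_1,\ldots,x_n$ of $\cF$ over $\Frac S$, and irreducible polynomials $F_1,\ldots,F_n\in S[x_1,\ldots,x_n]$, such that $F_j$ does not involve $x_j$ and is not divisible by any of $x_1,\ldots,x_n$.
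\end{defn}

We assume throughout that each $F_j$ has at least two terms as a Laurent polynomial in $x_1,\ldots,x_N$. This holds for sparse exchange polynomials and is preserved by mutation. It implies that $F_j$ has coprime coefficients and is irreducible in $\QQ[x_1^{\pm1},\ldots,x_N^{\pm1}]$.

For $j\le n$ put $y_j=F_j/x_j$, and let $\nu_j$ be the valuation of $\cF$ given by the order of divisibility by $F_j$ in the ring
\begin{equation}\label{ringj}
\QQ[y_j^{\pm1},\ x_i^{\pm1}\ (i\neq j)].
\end{equation}
Thus $\nu_j(x_i)=\delta_{ij}$. The \textit{exchange Laurent polynomial} is
$$\hat F_k=F_k\prod_{j\le n,\ j\ne k}x_j^{-\nu_j(F_k)},$$
so that $\nu_j(\hat F_k)=0$ for $j\neq k$.

\begin{defn}
The \textbf{\textit{mutation}} $t'=\mu_k(t)$ has $x_k'=\hat F_k/x_k$ and $x_i'=x_i$ for $i\ne k$. If $F_j$ does not involve $x_k$ then $F_j'=F_j$. Otherwise $\hat F_k$ contains no negative power of $x_j$, and we put
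$$Z=\hat F_k|_{x_j=0},\qquad G_j=F_j|_{x_k\leftarrow Z/x_k'}.$$
Then $F_j'$ is obtained from $G_j$ by removing all factors in common with $Z$, and multiplying by a Laurent monomial so as to get a polynomial divisible by no cluster variable.
\end{defn}

It is shown in \cite{LP} that $t'$ is a seed, that $\hat F_k'=\hat F_k$, and that $t$ is a mutation of $t'$. The variables and polynomials of a seed may be multiplied by units of $S$, and this changes the subsequent seeds only by units. The \textit{LP algebra} is generated over $S$ by the variables of all seeds obtained from a given one by mutation.

\subsection{The variety of a seed}

Let $T_t=\Spec\QQ[x_1^{\pm1},\ldots,x_N^{\pm1}]$, and let
$$X_k=\Spec\QQ[x_k,\ x_k',\ x_i^{\pm1}\ (i\ne k)]$$
be the hypersurface $x_kx_k'=\hat F_k$. It contains the tori $T_t$ and $T_{\mu_k(t)}$, which cover it up to codimension two. The complement of $T_t$ is the prime divisor $x_k=0$, whose valuation is $\nu_k$.

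\begin{defn}
The variety $U_t$ is obtained by gluing the smooth loci of $X_1,\ldots,X_n$ along $T_t$.
\end{defn}

The form $\omega=\bigwedge_{i=1}^N dx_i/x_i$ only changes sign under mutation, so it is regular on $U_t$.

\begin{prop}\label{codim}
The set of valuations of $\cF$ given by the prime divisors of $U_t$ is invariant under mutation.
\end{prop}

\begin{proof}
Let $t'=\mu_k(t)$. The hypersurface $X_k$ is the same for both seeds, so we must show $\nu_j=\nu_j'$ for $j\ne k$. The residue field $\kappa$ of $\nu_j$ has transcendence degree $N-1$, and is generated by the residues of the variables in (\ref{ringj}). Note that $x_k'$ is a $\nu_j$-unit. It suffices to show that $y_j'$ is a $\nu_j$-unit, and that the residues of $y_j'$ and the $x_i'$, $i\neq j$, generate $\kappa$. Indeed, $\nu_j$ is then centred at a prime of height one in the ring (\ref{ringj}) of $t'$, and this prime contains $F_j'=x_jy_j'$. Below, $l$ runs over the indices other than $j$ and $k$.

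\textbf{Case 1}: $F_j$ does not involve $x_k$. Then $y_j'=y_j$, and $\hat F_k$ is a Laurent polynomial in $y_j$ and the $x_l$. The claim follows from $x_k=\hat F_k/x_k'$.

\textbf{Case 2}: $F_j$ involves $x_k$. Every non-zero Laurent polynomial in the $x_l$ is now a $\nu_j$-unit. Hence $G_j=hF_j'$, where $h$ is a Laurent polynomial in $x_k'$ and the $x_l$, and is a $\nu_j$-unit. In the ring $\QQ[x_j,x_k'^{\pm1},x_l^{\pm1}]$ we have $x_k\equiv Z/x_k'$ modulo $x_j$, and therefore $F_j=G_j+x_jB$ for some $B$ in this ring. So
$$y_j=hy_j'+B.$$
Thus $\nu_j(y_j')\ge0$, and the residues of $y_j'$, $x_k'$ and the $x_l$ generate $\kappa$. The residues of $x_k'$ and the $x_l$ satisfy the relation $F_j'=0$, so the residue of $y_j'$ is transcendental over them. In particular it is non-zero.
\end{proof}

Let $\cU$ be the intersection of the corresponding valuation rings. We obtain at once:

\begin{cor}\label{upper}
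The ring $\cU$ contains every cluster variable. Its elements are Laurent polynomials over $\QQ$ in every seed. An element of $\cF$ which is Laurent in one seed and in the $n$ neighbouring seeds belongs to $\cU$.
\end{cor}

\subsection{Tropical points}

A vector $w\in\ZZ^N$ defines a valuation of $\cF$ by
$$w\Big(\sum a_mx^m\Big)=\min\{\langle w,m\rangle: a_m\ne0\}.$$
We call these valuations \textbf{\textit{tropical points}}. The set of tropical points does not depend on the seed, because the $w$-initial forms of $x_1',\ldots,x_N'$ are algebraically independent. We write $w_t=(w(x_1),\ldots,w(x_N))$ for the coordinates of $w$ in the seed $t$, and identify $w$ with $w_t$ when $t$ is fixed. For non-zero $f\in\cU$, the Newton polytope of $f$ in $t$ is
\begin{equation}\label{newton}
\Newt_t(f)=\{m\in\RR^N:\langle w_t,m\rangle\ge w(f)\text{ for all tropical points }w\}.
\end{equation}

\section{Loops and gluing}

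\subsection{Loops and gauge transformations}

A \textit{base point} is a vector $v\in\RR^N$ whose entries are linearly independent over $\QQ$. Let $K=K_v$ be the field of Hahn series $\sum_{\lambda\in\QQ^N}a_\lambda p^\lambda$, with $a_\lambda\in\CC$ and with support well ordered by $\langle v,\lambda\rangle$. It is complete for the absolute value given by $|p^\lambda|=e^{-\langle v,\lambda\rangle}$, which is trivial on the residue field $\CC$, and it is algebraically closed \cite{Mac}. The commuting derivations $\partial_i=p_i\,\partial/\partial p_i$ satisfy $|\partial_ic|\le|c|$.

Fix $\rho\in|K^*|$ with $\rho<1$. Let $\cC$ be the Banach algebra of series $\sum_{j\in\ZZ}c_jz^j$ over $K$ with $|c_j|\rho^j\to0$ as $|j|\to\infty$, with norm $\max|c_j|\rho^j$. Let $\cD\subset\cC$ be the subalgebra of series without negative powers. These are the analytic functions on the circle $|z|=\rho$ and on the disc $|z|\le\rho$; see \cite[Chapter 2]{FP}. The ring $\cD$ is a principal ideal domain whose maximal ideals are the points $z_0\in K$ of the disc. We call elements of $\Frac\cD$ \textit{meromorphic}, and elements of norm less than $1$ \textit{small}. For $E\in\cC$ we write $E=E^++E^-$, where $E^+\in\cD$ and $E^-$ has only negative powers. The $\partial_i$ act on coefficients. Operations on $N$-tuples are taken coordinatewise, and $\gamma^u$ means $\prod\gamma_i^{u_i}$.

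\begin{defn}
A \textbf{\textit{loop}} of \textit{degree} $m\in\ZZ^N$ and \textit{phase} $a\in(\CC^*)^N$ is an $N$-tuple $\gamma$ with
$$\gamma_i=a_i\,p_i\,z^{m_i}\exp(E_i),$$
where $E\in\cC^N$ is small. It is \textit{normalised} if $E^+=0$.
\end{defn}

\begin{lem}\label{poly}
Let $\gamma$ be a loop, and suppose $\gamma^u\in z^b\cD$ for some $u\in\ZZ^N$. Then $d=\langle u,m\rangle-b$ is non-negative, and $z^d\exp\langle u,E^-\rangle$ is a monic polynomial of degree $d$ whose roots satisfy $|z|<\rho$.
\end{lem}

\begin{proof}
This series lies in $\cD$, because $\exp\langle u,E^+\rangle$ is a unit of $\cD$. It is also the sum of $z^d$ and lower powers of $z$ of smaller norm.
\end{proof}

For small $\epsilon\in\cD^N$, define the \textbf{\textit{gauge transformation}} $g_\epsilon$ of $\cC$ by
$$g_\epsilon(h)=\sum_{\beta\in\NN^N}\frac{\epsilon^\beta}{\beta!}\,\partial^\beta h.$$
This is the Taylor series for the substitution $p\leftarrow p\exp(\epsilon)$. It is a continuous ring homomorphism which fixes $\CC$ and $z$ and maps $\cD$ into $\cD$. Directly from the definition,
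\begin{equation}\label{lip}
\|g_\epsilon(h)-g_{\epsilon'}(h)\|\le\|h\|\,\|\epsilon-\epsilon'\|,\qquad g_\epsilon g_{\epsilon'}=g_{\epsilon+g_\epsilon(\epsilon')}.
\end{equation}
Given $\epsilon'$, the equation $\epsilon=-g_\epsilon(\epsilon')$ has a small solution by the contraction principle. So the gauge transformations form a group. This group acts on the loops of given degree and phase by $E\mapsto\epsilon+g_\epsilon(E)$. We call its orbits \textbf{\textit{classes}}.

\begin{lem}\label{gauge}
For each small $H\in\cD^N$, each class contains exactly one loop with $E^+=H$. Within a class, $E^-$ is a $1$-Lipschitz function of $H$. In particular, each class contains exactly one normalised loop.
\end{lem}

\begin{proof}
Let $E_0$ be the exponent of one loop in the class. We must solve
$$\epsilon=H-g_\epsilon(E_0)^+.$$
By (\ref{lip}) the right hand side is a contraction in $\epsilon$, and it preserves the closed ball of radius $\max(\|H\|,\|E_0\|)$. So there is a unique small solution, and by the ultrametric inequality $H\mapsto\epsilon$ is an isometry. Now apply (\ref{lip}) to $E^-=g_\epsilon(E_0)^-$.
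\end{proof}

\begin{rmk}\label{phase}
For $a\in(\CC^*)^N$ there is an isometric $\CC$-automorphism of $K$ which sends $p$ to $ap$ and commutes with the $\partial_i$. Every condition we impose on loops is preserved by such automorphisms. The number of classes satisfying the condition is therefore the same for each phase, and we always count classes of one fixed phase.
\end{rmk}

\subsection{Gluing loops}

Let $\tau_1,\ldots,\tau_s\in\CC$ be distinct and let $m^1,\ldots,m^s\in\ZZ^N$.

\begin{defn}
A \textbf{\textit{glued loop}} of degrees $m^1,\ldots,m^s$ is an expression
$$\gamma=p\,\prod_{j=1}^s(z-\tau_j)^{m^j}\exp\big(L_j(z-\tau_j)\big),$$
where each $L_j\in\cC^N$ is small and has only negative powers.
\end{defn}

On the circle $|z-\tau_j|=\rho$, written in the coordinate $z_j=z-\tau_j$, a glued loop restricts to a loop of degree $m^j$ and phase $\prod_{l\ne j}(\tau_j-\tau_l)^{m^l}$. This loop has $E^-=L_j$, and $E^+$ is equal to
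\begin{equation}\label{fixed}
H_j=\sum_{l\ne j}\Big(m^l\log\Big(1+\frac{z_j}{\tau_j-\tau_l}\Big)+L_l(z_j+\tau_j-\tau_l)\Big).
\end{equation}

\begin{prop}[Gluing]\label{glue}
Choose for each $j$ a class of loops of this degree and phase. There is exactly one glued loop whose restrictions lie in the chosen classes.
\end{prop}

\begin{proof}
By Lemma \ref{gauge}, membership of the $l$-th class makes $L_l$ a $1$-Lipschitz function of $H_l$. Then (\ref{fixed}) is a fixed point equation for $(H_1,\ldots,H_s)$. If $L=\sum_{b\ge1}c_bz^{-b}$ then $|c_b|\le\rho^b\|L\|$, and $|\tau_j-\tau_l|=1$, so
$$\|L(z_j+\tau_j-\tau_l)\|\le\rho\|L\|.$$
The logarithms have norm $\rho$. Hence the right hand side of (\ref{fixed}) takes values in the closed ball of radius $\rho$ and is a contraction.
\end{proof}

\section{Discs in the variety of a seed}

In this section the entries of a loop are the values of the coordinates $x_1,\ldots,x_N$ of a seed $t$. We regard $\NN^n$ as the subset $\NN^n\times\{0\}$ of $\ZZ^N$, and write $e_1,\ldots,e_N$ for the standard basis.

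\subsection{Discs and curves}

A tuple of non-zero meromorphic functions is a point of $T_t$ with values in $\Frac\cD$. We say it \textit{maps $z_0$ into $U_t$} if it extends to a point of $U_t$ with values in the local ring at $z_0$.

\begin{defn}
Let $w$ be a tropical point. A \textbf{\textit{$w$-disc}} is a loop whose entries are meromorphic, have orders $w_1,\ldots,w_N$ at $z=0$, and which maps every other point of the disc into $U_t$.
\end{defn}

Gauge transformations are automorphisms of $\cD$ fixing $z$, so they preserve $w$-discs. The $x_i$ are regular on $U_t$ and the frozen ones are invertible, so by Lemma \ref{poly} the degree of a $w$-disc lies in $w+\NN^n$.

We will use the following observation repeatedly. Given derivations $D_1,\ldots,D_N$, put
$$J(D_1,\ldots,D_N)=\det\big(D_i\gamma_j/\gamma_j\big).$$
Suppose $\gamma$ maps $z_0$ into $U_t$. Near the image point we can write $\omega=h\,dh_1\wedge\cdots\wedge dh_N$ with regular functions $h,h_j$, and then
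\begin{equation}\label{jac}
J(D_1,\ldots,D_N)=h(\gamma)\det\big(D_i(h_j(\gamma))\big).
\end{equation}
So $J$ has no pole at $z_0$, provided the $D_i$ preserve the local ring at $z_0$.

\begin{lem}\label{generic}
\textup{(a)} A $w$-disc defines an embedding $\cF\to\Frac\cD$ under which the order at $z=0$ restricts to $w$. It maps each $z_0\ne0$ to a point of $U_t$ of codimension at most one.

\textup{(b)} A loop with meromorphic entries which maps every point of the disc, including $0$, into $U_t$ has degree $0$.
\end{lem}

\begin{proof}
(a) The function $J=J(\partial_1,\ldots,\partial_N)$ has no pole at any $z_0\neq 0$, by (\ref{jac}). It has none at $0$ since $\partial_iz=0$. So $J\in\cD$. Also $J=\det(\delta_{ij}+\partial_iE_j)$, so $J-1$ is small and $J$ vanishes nowhere on the disc.

At $z=0$ this shows that the leading coefficients of the $\gamma_i$ are algebraically independent over $\QQ$, which gives the first statement. At $z_0\ne0$, writing $\phi_j=h_j(\gamma)$, it shows that the matrix $((\partial_i\phi_j)(z_0))$ is invertible. Since
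$$\partial_i(\phi_j(z_0))=(\partial_i\phi_j)(z_0)+\phi_j'(z_0)\,\partial_iz_0,$$
the matrix $(\partial_i(\phi_j(z_0)))$ has rank at least $N-1$. So the residue field of the image point has transcendence degree at least $N-1$.

(b) Replace $\partial_i$ by $z\,d/dz$ in $J$. By (\ref{jac}) the resulting function lies in $\cD$ and vanishes at $0$. It differs from the integer $m_i$ by a small function, so $m_i=0$.
\end{proof}

\begin{defn}
Fix distinct $\tau_1,\ldots,\tau_s\in\QQ$ and tropical points $w^1,\ldots,w^s$. A \textbf{\textit{curve}} of degree $m$ is a tuple of rational functions
$$\gamma_i=p_i\,P_i(z)\prod_j(z-\tau_j)^{w^j_i},\qquad\deg\gamma_i=m_i,$$
where each $P_i$ is a monic polynomial not vanishing at any $\tau_j$, which maps $\mathbb{A}^1\setminus\{\tau_1,\ldots,\tau_s\}$ into $U_t$.
\end{defn}

\begin{lem}\label{rigid}
The number of curves of degree $m$ over $K_v$ is finite and independent of $v$.
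\end{lem}

\begin{proof}
The curves form a constructible set defined over $\QQ(p)$. It suffices to show that a curve over any algebraically closed field $K'\supset\QQ(p)$ has coefficients algebraic over $\QQ(p)$. Extend the $\partial_i$ to $K'$, and let $D$ be a derivation of $K'$ over $\QQ(p)$. For any $N$ of these derivations, the rational function $J$ is regular at the $\tau_j$ and at infinity, and by (\ref{jac}) it is regular elsewhere. So it equals its value at infinity. This value is $1$ for $(\partial_1,\ldots,\partial_N)$, and is $0$ if any one $\partial_i$ is replaced by $D$. By Cramer's rule $D\gamma=0$. So the coefficients of the $P_i$ are killed by every such $D$, and are algebraic.
\end{proof}

By Lemma \ref{poly}, the normalised $w$-discs of phase $1$ are the curves with $s=1$, $\tau_1=0$ and $w^1=w$ for which all roots of the $P_i$ satisfy $|z|<\rho$. Hence the number of classes of $w$-discs of degree $m$ is finite, and is constant for $\rho$ close enough to $1$. Denote this constant by $n_v(w,m)$.

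\begin{defn}
In the ring $R=\QQ[[\chi_1,\ldots,\chi_n]][\chi_1^{\pm1},\ldots,\chi_N^{\pm1}]$ we define
$$W_w^v=\sum_{m\in w+\NN^n}n_v(w,m)\,\chi^m.$$
\end{defn}

The only normalised $w$-disc of degree $w$ is $pz^w$. Thus $W_w^v\in\chi^w(1+\mathfrak{m})$, where $\mathfrak{m}$ is the maximal ideal of $\QQ[[\chi_1,\ldots,\chi_n]]$.

\subsection{Changing the base point}

An automorphism of $R$ is \textit{pointed} if it is given by a substitution $\chi_i\leftarrow\chi_i(1+h_i)$, $1\le i\le N$, with $h_i\in\mathfrak{m}$. Every such substitution is invertible, and they form a group.

\begin{prop}\label{base}
For any base points $v$ and $v'$ there is a pointed automorphism of $R$ sending $W_w^v$ to $W_w^{v'}$ for all $w$.
\end{prop}

\begin{proof}
Let $\CT$ denote the constant term. We first show that $\CT(W^v_{w^1}\cdots W^v_{w^s})$ is the number of curves of degree $0$.

Let $\gamma$ be such a curve, and consider the roots of $P_1\cdots P_N$. Suppose a root $z_0$ of largest absolute value has $|z_0|>1$. Put $z=z_0(1+\zeta)$. Each $\gamma_i$ is $p_i$ times a product of factors $(1-\alpha/z)^{\pm1}$ with $|\alpha|\le|z_0|$. For $\rho$ close to $1$, on the circle $|\zeta|=\rho$, the function $1-\alpha/z$ is $1+\text{small}$ times either $\zeta$ or a non-zero complex number, according as $|\alpha-z_0|<|z_0|$ or not. So $\gamma$ is a loop in $\zeta$ of non-zero degree which maps the whole disc into $U_t$. This contradicts Lemma \ref{generic}(b). Hence all roots satisfy $|z_0|\le1$. If some root has $|z_0-\tau_j|=1$ for all $j$, the substitution $z=z_0+\zeta$ gives the same contradiction.

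Therefore, for $\rho$ close to $1$, each curve of degree $0$ is a glued loop whose $j$-th restriction is a $w^j$-disc, with degrees adding up to $0$. Conversely, each such glued loop is a curve, by Lemma \ref{poly}. The claim now follows from Proposition \ref{glue}. By Lemma \ref{rigid}, the constant term is independent of $v$.

Each element of $R$ is uniquely a series $\sum a_wW_w^v$, where $w$ runs over finitely many translates of $\NN^n$. Define a linear bijection $\Psi$ of $R$ by $\Psi(\sum a_wW_w^v)=\sum a_wW_w^{v'}$. Only finitely many terms contribute to the constant term of a product of such series. So, for $h_1,h_2,h_3\in R$,
$$\CT\big(\Psi(h_1)\Psi(h_2)\Psi(h_3)\big)=\CT(h_1h_2h_3)=\CT\big(\Psi(h_1h_2)\Psi(h_3)\big).$$
Letting $\Psi(h_3)$ run over the monomials shows that $\Psi$ is multiplicative. It respects the infinite sums above and sends $\chi^u$ into $\chi^u(1+\mathfrak{m})$, so it is a pointed automorphism.
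\end{proof}

\begin{defn}
A \textbf{\textit{mirror system}} for $t$ is the image $(W_w)$ of the family $(W^v_w)$ under a pointed automorphism. It is \textit{adapted} to a basis $u_1,\ldots,u_N$ of $\ZZ^N$ if $W_{u_i}=\chi^{u_i}$ for all $i$.
\end{defn}

By Proposition \ref{base} this notion does not depend on $v$. A system adapted to any given basis is obtained by applying the inverse of the pointed automorphism $\chi^{u_i}\mapsto W^v_{u_i}$.

\subsection{Changing the seed}

Let $t'=\mu_k(t)$, and let $M$ be a vertex of the Newton polytope of $\hat F_k$. Define a function $r\ge0$ on tropical points, and a linear involution $L$ of $\ZZ^N$, by
$$r(w)=\langle w_t,M\rangle-w(\hat F_k),\qquad (Lu)_k=\langle u,M\rangle-u_k,\qquad (Lu)_i=u_i\quad(i\ne k).$$
Since $M_k=0$, the value $r(w)$ does not depend on the $k$-th coordinate of $w$. We have $w_{t'}=L(w_t+r(w)e_k)$. We identify the monomials for the two seeds by $\chi'^{Lu}=\chi^u$, that is,
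\begin{equation}\label{ident}
\chi_k'=\chi_k^{-1},\qquad\chi_i'=\chi_i\chi_k^{M_i}\quad(i\ne k).
\end{equation}

\begin{prop}\label{seed}
There is a family of series $W_w=\sum_{e\in\NN^n}c_{w,e}\chi^{w_t+e}$ such that:
\begin{enumerate}
\item[\textup{(a)}] it is a mirror system for $t$ and, under \textup{(\ref{ident})}, also for $t'$;
\item[\textup{(b)}] the terms of $W_w$ with $e\in\NN e_k$ add up to $\chi^{w_t}(1+\chi_k)^{r(w)}$, which equals $\chi'^{\,w_{t'}}(1+\chi_k')^{r(w)}$;
\item[\textup{(c)}] it is adapted to a basis $u_1,\ldots,u_N$ with $r(u_i)=0$, and hence, as a system for $t'$, to the basis $Lu_1,\ldots,Lu_N$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a base point $v$ for $t$ such that $\langle v,\cdot\rangle$ is minimised on the Newton polytope of $\hat F_k$ at $M$. For $t'$ use the same field $K_v$, with $p_k$ replaced by $p^M/p_k$. This does not change the group of gauge transformations.

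Let $\gamma$ be a $w$-disc of degree $m$ for $t$. If $\rho$ is close to $1$, in terms of $m$ only, then $\hat F_k(\gamma)$ is a non-zero integer times $\gamma^M(1+\text{small})$. So replacing $\gamma_k$ by $\hat F_k(\gamma)/\gamma_k$ gives a loop of degree $Lm$ for $t'$. By Lemma \ref{generic}(a) it has orders $w_{t'}$ at $0$. By the same lemma and Proposition \ref{codim}, it maps every other point into $U_{t'}$. This operation is reversible and commutes with gauge transformations. Hence the family $(W_w^v)$ satisfies (a).

A normalised $w$-disc of degree $w+de_k$ has $\gamma_i=p_iz^{w_i}$ for $i\neq k$ and $\gamma_k=p_kz^{w_k}P(z)$, with $P$ monic of degree $d$. The Laurent polynomial $\hat F_k(pz^w)$ is irreducible in $\QQ[p^{\pm1},z^{\pm1}]$, so its non-zero roots are simple. It follows that $\gamma$ maps the roots of $P$ into $U_t$ if and only if $P$ divides $\hat F_k(pz^w)$. The latter has order $w(\hat F_k)$ at $0$, and its dominant term on $|z|=1$ has degree $\langle w,M\rangle$. So it has $r(w)$ roots with $0<|z|<1$, and there are $\binom{r(w)}{d}$ choices of $P$. Thus $(W_w^v)$ satisfies (b).

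By (a), the exponents $e$ occurring in $W^v_w$ satisfy
\begin{equation}\label{support}
e\in\NN^n,\qquad e_{(k)}\le r(w)+\langle e,M\rangle,
\end{equation}
where $e_{(k)}$ is the $k$-th entry of $e$. Let $\Sigma$ be the monoid of those $e\in\NN^n$ with $e_{(k)}\le\langle e,M\rangle$. The cone $r=0$ has full dimension, so it contains a basis $u_1,\ldots,u_N$ of $\ZZ^N$. The substitution $\chi^{u_i}\mapsto W^v_{u_i}$ multiplies each monomial by a series supported on $\Sigma$ with constant term $1$, and so does its inverse. The inverse is therefore pointed for both seeds. Applying it to $(W^v_w)$ gives (c) and preserves (a). It preserves (b) because $\Sigma\cap\NN e_k=\{0\}$.
\end{proof}

Note that the system of Proposition \ref{seed} also satisfies (\ref{support}).

\section{Expansion formulae}

\subsection{Loops in the mirror}

From now on the entries of a loop are the values of $\chi_1,\ldots,\chi_N$. Fix a seed $t$, a mirror system $(W_w)$, and a base point with positive entries. If $\gamma$ is a loop of degree $m$ and $\rho$ is close to $1$, in terms of $m$ only, then $\gamma_1,\ldots,\gamma_n$ are small. So every element of $R$ can be evaluated at $\gamma$.

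\begin{defn}
Let $f\in\cU$ be non-zero. An \textbf{\textit{$f$-loop}} is a loop $\gamma$ such that
$$W_w(\gamma)\in z^{w(f)}\cD\qquad\text{for every tropical point }w.$$
\end{defn}

\begin{lem}\label{floop}
The set of $f$-loops of degree $m$ is a union of classes. The number of these classes does not depend on the mirror system, and is zero unless $m\in\Newt_t(f)$.
\end{lem}

\begin{proof}
Gauge transformations commute with evaluation and preserve each $z^b\cD$. A pointed automorphism permutes the loops of given degree and phase, by substitution, and commutes with gauge transformations. This proves the first two statements. Finally, $W_w(\gamma)$ is a non-zero constant times $z^{\langle w,m\rangle}(1+\text{small})$, so its coefficient of $z^{\langle w,m\rangle}$ is non-zero. For an $f$-loop this forces $\langle w,m\rangle\ge w(f)$, and we apply (\ref{newton}).
\end{proof}

We will see in Proposition \ref{product} that the number of classes is finite, and is constant for $\rho$ close to $1$. Denote it by $N_t(f,m)$, and define
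\begin{equation}\label{theta}
\vartheta_t(f)=\sum_{m\in\Newt_t(f)\cap\ZZ^N}N_t(f,m)\,x^m.
\end{equation}
This is a Laurent polynomial in the variables of $t$, with non-negative integer coefficients.

\subsection{A finite scheme of loops}

Fix a mirror system $W_w=\sum_ec_{w,e}\chi^{w+e}$ adapted to a basis $u_1,\ldots,u_N$, non-zero elements $f_1,\ldots,f_s\in\cU$, and $m\in\ZZ^N$. Regarding each $u_i$ as a tropical point, put
$$d_i=\langle u_i,m\rangle-\sum_ju_i(f_j).$$

A \textit{parameter ring} is a Noetherian domain $A\supset\QQ$, complete with respect to an ideal $\fa$, together with elements $\tau,p_1,\ldots,p_n$ such that, for each $w$, the terms $c_{w,e}p^e$ tend to $0$. Put $\tau_j=j\tau$ and $\Delta=\prod_{j=1}^s(z-\tau_j)$.

We now define an $A$-algebra $Z_A$. If some $d_i$ is negative, let $Z_A=0$. Otherwise let $P_i(z)$ be a monic polynomial of degree $d_i$ with indeterminate coefficients. In the polynomial ring over $A$ on all these coefficients, let $I$ be the ideal generated by $\fa$ and the coefficients of the remainders of $\Delta^{d_i}$ on division by $P_i$. Let $\Lambda$ be the $I$-adic completion. Write $\Lambda\langle z\rangle$ and $\Lambda\langle z,\Delta^{-1}\rangle$ for the $I$-adic completions of $\Lambda[z]$ and $\Lambda[z,\Delta^{-1}]$. Each $P_i$ is invertible in the latter ring, so there is a unique $N$-tuple $\eta$ of units of that ring with
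$$\eta^{u_i}=P_i(z)\prod_j(z-\tau_j)^{u_i(f_j)}.$$
Each $\eta_i$ is a quotient of monic polynomials, and has degree $m_i$. Put
\begin{equation}\label{Phi}
\Phi_w=\prod_j(z-\tau_j)^{-w(f_j)}\sum_ec_{w,e}\,p^e\,\eta^{w+e}\ \in\Lambda\langle z,\Delta^{-1}\rangle.
\end{equation}

\begin{defn}
$Z_A$ is the quotient of $\Lambda$ obtained by imposing $\Phi_w\in\Lambda\langle z\rangle$ for all $w$. That is, we expand each $\Phi_w$ modulo $\Lambda\langle z\rangle$ in the elements $z^a\Delta^{-b}$, with $0\le a<s$ and $b\ge1$, and set all the coefficients to zero.
\end{defn}

\begin{lem}\label{finite}
The $A$-module $Z_A$ is finitely generated, and $I$ is nilpotent in $Z_A/\fa Z_A$, in each of the following cases.
\begin{enumerate}
\item[\textup{(i)}] $p_1,\ldots,p_n\in\fa$.
\item[\textup{(ii)}] The system is that of Proposition \ref{seed}, $m_k=0$, the elements $\tau$ and $p_i$ $(i\ne k)$ lie in $\fa$, and $1+p_k$ is invertible.
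\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ be the quotient of $Z_A/\fa Z_A$ by a prime ideal. We claim that each $P_i$ divides a power of $\Delta$ in $B[z]$. Division with remainder by a monic polynomial is continuous, so a monic polynomial which divides a polynomial in $B\langle z\rangle$ also divides it in $B[z]$.

In case (i), the image of $\Phi_{-u_i}$ is $P_i^{-1}$ times powers of the $z-\tau_j$, and the claim follows.

In case (ii) we have $\Delta=z^s$ in $B[z]$, and by Proposition \ref{seed}(b) the image of $\Phi_w$ is a power of $z$ times $\eta^w(1+p_k\eta_k)^{r(w)}$. Take $w=\pm e_k$, for which $r(w)=0$. We find that both $\eta_k$ and $\eta_k^{-1}$ are Laurent polynomials in $z$. Since $\eta_k$ is a quotient of monic polynomials and has degree $m_k=0$, it equals $1$. So the image of $\Phi_{-u_i}$ is $P_i^{-1}$ times a power of $z$ and a unit of $B$, and the claim follows again.

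As $B$ is a domain, $P_i$ divides $\Delta^{d_i}$. So $I$ lies in every prime of the Noetherian ring $Z_A/\fa Z_A$, and is nilpotent there. The ring $\Lambda/I\Lambda$ is finite over $A/\fa$, because the coefficients of a monic factor of a monic polynomial are integral over the coefficients of that polynomial. Hence $Z_A/\fa Z_A$ is finite over $A/\fa$. Since $A$ is complete and $Z_A$ is $\fa$-adically separated, $Z_A$ is finite over $A$.
\end{proof}

When $Z_A$ is finite, let $\#Z_A$ be the number of $A$-algebra homomorphisms from $Z_A$ to an algebraically closed field containing $A$.

\begin{rmk}\label{change}
Let $A\to A'$ be an injective homomorphism of parameter rings which maps $\fa$ into $\fa'$ and respects $\tau$ and the $p_i$. By construction $Z_{A'}$ is the completion of $Z_A\otimes_AA'$. If Lemma \ref{finite} applies to $A$, this tensor product is finite over $A'$ and already complete. So $\#Z_{A'}=\#Z_A$.
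\end{rmk}

\begin{prop}\label{product}
The numbers $N_t(f,m)$ are well defined and finite. If $A=\CC[[p_1,\ldots,p_n]]$ and $\tau\in\CC^*$, then $\#Z_A$ is the coefficient of $x^m$ in $\vartheta_t(f_1)\cdots\vartheta_t(f_s)$.
\end{prop}

\begin{proof}
Our base point has positive entries, so $A\subset K$. By Lemma \ref{finite}(i), an $A$-algebra homomorphism $Z_A\to K$ takes values of absolute value at most $1$, and sends the generators of $I$ to small elements. So these homomorphisms correspond to the tuples of monic polynomials $P_i\in K[z]$, of degrees $d_i$, such that
\begin{itemize}
\item each root of each $P_i$ is at distance less than $1$ from some $\tau_j$, and
\item each $\Phi_w$ has principal part zero at each $\tau_j$, in its Mittag-Leffler decomposition.
\end{itemize}
There are finitely many such tuples, so for $\rho$ close to $1$ all their roots are at distance less than $\rho$ from the $\tau_j$.

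For a tuple with roots so placed, $\gamma=p\eta$ is a glued loop whose degrees add up to $m$. For $\rho$ close to $1$ the series (\ref{Phi}) converges uniformly on the region $|z|\le1$, $|z-\tau_j|\ge\rho$. So its principal part at $\tau_j$ is the negative part of its expansion on the circle $|z-\tau_j|=\rho$. We have
$$p^w\,\Phi_w=W_w(\gamma)\prod_j(z-\tau_j)^{-w(f_j)},$$
and $z-\tau_l$ is a unit on the $j$-th disc for $l\neq j$. The second condition therefore says that the $j$-th restriction of $\gamma$ is an $f_j$-loop, for each $j$.

Conversely, take a glued loop of total degree $m$ whose $j$-th restriction is an $f_j$-loop for each $j$. Since $W_{u_i}=\chi^{u_i}$, Lemma \ref{poly} shows that it equals $p\eta$ for a unique tuple of monic polynomials with roots so placed.

By Proposition \ref{glue}, $\#Z_A$ is thus the number of ways to choose a class of $f_j$-loops for each $j$, with degrees adding up to $m$. The case $s=1$ gives the first statement, and the general case gives the second.
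\end{proof}

\subsection{Expansion formulae under mutation}

Let $t'=\mu_k(t)$. For a Laurent polynomial $h$ in the variables of $t$, or of $t'$, let $[h]_0$ be the sum of its terms not involving $x_k$, or $x_k'$, respectively.

\begin{prop}\label{wall}
For all non-zero $f_1,\ldots,f_s\in\cU$,
$$\big[\vartheta_t(f_1)\cdots\vartheta_t(f_s)\big]_0=\big[\vartheta_{t'}(f_1)\cdots\vartheta_{t'}(f_s)\big]_0.$$
\end{prop}

\begin{proof}
Use the system of Proposition \ref{seed} for both seeds, and fix $m$ with $m_k=0$. Write $p$ for $p_1,\ldots,p_n$, and $\bar p$ for the same list with $p_k$ omitted. Consider the parameter rings
\begin{gather*}
A_1=\CC[[p]],\qquad A_2=\QQ[\tau][[p]],\qquad A_3=\QQ[[\tau,p]],\\
A_4=\QQ[p_k,(1+p_k)^{-1}][[\tau,\bar p]],\qquad A_5=\QQ(p_k)[[\tau,\bar p]].
\end{gather*}
In each case $\fa$ is generated by the power series variables, and in $A_1$ the element $\tau$ is a transcendental complex number. The rings $A_4$ and $A_5$ are parameter rings by (\ref{support}). There are injections
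$$A_1\longleftarrow A_2\longrightarrow A_3\longleftarrow A_4\longrightarrow A_5.$$
Lemma \ref{finite}(i) applies to $A_2$, and Lemma \ref{finite}(ii) applies to $A_4$. By Remark \ref{change} and Proposition \ref{product}, the coefficient of $x^m$ on the left hand side is $\#Z_{A_5}$.

In the same way, the coefficient on the right hand side is $\#Z'_{A_5'}$, where primes denote the objects built from $t'$. Following (\ref{ident}), identify $A_5'$ with $A_5$ by $p_k'=p_k^{-1}$ and $p_i'=p_ip_k^{M_i}$. Since $m_k=0$ we have $\langle Lu_i,m\rangle=\langle u_i,m\rangle$, so $d_i'=d_i$. Hence $\Lambda'=\Lambda$ and $\eta'^{Lu}=\eta^u$. By Proposition \ref{seed}(a), $\Phi_w'=p_k^{-r(w)}\Phi_w$. So $Z'_{A_5'}=Z_{A_5}$.
\end{proof}

\begin{exmp}
Let $n=1$, $N=2$ and $F_1=1+x_2$. For $M=0$ we may take $W_w=\chi^w(1+\chi_1)^{[-w_2]_+}$, which is adapted to the standard basis. Let $f_1=x_1$, $f_2=x_1'$ and $m=(0,1)$. Then $\eta_1=(z-\tau_1)/(z-\tau_2)$ and $\eta_2=z-\alpha$, and the equation for $w=(0,-1)$ gives
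$$\alpha=\frac{\tau_2+p_1\tau_1}{1+p_1}.$$
For small $p_1$ this root is near $\tau_2$, and accounts for the term $x_2/x_1$ of $x_1'$. For large $p_1$ it is near $\tau_1$, and accounts for the term $x_2/x_1'$ of $x_1$.
\end{exmp}

\begin{lem}\label{vertex}
We have $\vartheta_t(x_k)=x_k$. Moreover, $N_t(x_k',m)=1$ for every vertex $m$ of $\Newt_t(x_k')$.
\end{lem}

\begin{proof}
In both cases we use a system adapted to a basis with $\langle u_i,m\rangle=u_i(f)$ for all $i$. By Lemma \ref{poly}, the only possible normalised $f$-loop of phase $1$ is then $pz^m$. It is an $f$-loop provided that every exponent $u$ occurring in $W_w$ satisfies $\langle u,m\rangle\ge w(f)$.

For $f=x_k$ the Newton polytope is the point $m=e_k$. Any basis will do, and the inequality holds since $u\in w_t+\NN^n$.

For $f=x_k'$ write $m=M-e_k$, where $M$ is a vertex of the Newton polytope of $\hat F_k$, and use the system of Proposition \ref{seed} for this $M$. Then $\langle u_i,m\rangle-u_i(f)=r(u_i)=0$. Since $Lu\in w_{t'}+\NN^n$, we have $\langle u,m\rangle=(Lu)_k\ge w(x_k')$.
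\end{proof}

\begin{thm}\label{mutate}
Suppose that $\vartheta_t(x_k')=x_k'$. Then $\vartheta_t(f)=\vartheta_{t'}(f)$ in $\cF$, for every non-zero $f\in\cU$.
\end{thm}

\begin{proof}
By Lemma \ref{vertex}, $\vartheta_t(x_k)=x_k$ and $\vartheta_{t'}(x_k')=x_k'$. By (\ref{theta}), $\vartheta_{t'}(x_k)=G/x_k'$ for some $G$ not involving $x_k'$. Proposition \ref{wall}, applied to the pair $x_k,x_k'$, gives $G=\hat F_k$. So $\vartheta_{t'}(x_k)=x_k$.

Write $\vartheta_t(f)=\sum_{d\in\ZZ} a_dx_k^d$ and $\vartheta_{t'}(f)=\sum_{d\in\ZZ} b_dx_k'^{-d}$, with coefficients in the remaining variables. Let $d\ge0$. Applying Proposition \ref{wall} to $f$ and $d$ copies of $x_k'$ gives $a_d\hat F_k^d=b_d$. Applying it to $f$ and $d$ copies of $x_k$ gives $a_{-d}=b_{-d}\hat F_k^d$. Hence $a_dx_k^d=b_dx_k'^{-d}$ for all $d\in\ZZ$.
\end{proof}

\section{Positivity for LP algebras}

\subsection{Proof of the Main Theorem}

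The Main Theorem is contained in the following expansion formula.

\begin{thm}\label{main}
Suppose the exchange polynomials of some seed $t_0$ are sparse. Then the signs of the cluster variables can be chosen so that, for every cluster variable $f$ and every seed $t$,
$$f=\vartheta_t(f)=\sum_mN_t(f,m)\,x^m.$$
\end{thm}

\begin{proof}
Write $\tilde f=\vartheta_{t_0}(f)$. This depends only on the numbers $w(f)$, so it is not affected by the sign of $f$.

In the seed $t_0$, every lattice point of $\Newt_{t_0}(x_k')$ is a vertex and has coefficient $1$ in $x_k'$. So $\vartheta_{t_0}(x_k')=x_k'$ for each $k$, by Lemma \ref{vertex}. By Theorem \ref{mutate}, $\tilde f$ is Laurent in $t_0$ and in its $n$ neighbours. By Corollary \ref{upper}, it is Laurent in every seed. By (\ref{newton}) and (\ref{theta}) we have $w(\tilde f)\ge w(f)$ for all $w$. In a seed containing $f$, these inequalities confine the exponents of $\tilde f$ to a single point. Therefore
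\begin{equation}\label{scalar}
\tilde f\in\QQ f\qquad\text{for every cluster variable }f.
\end{equation}

We now show, by induction on the number of mutations from $t_0$ to $t$, that each variable $x$ of $t$ satisfies $\tilde x=\pm x$, and that $\vartheta_t=\vartheta_{t_0}$ once the signs in $t$ are chosen so that $\tilde x=x$. This holds for $t_0$ by Lemma \ref{vertex}. Assume it for $t$, and let $t'=\mu_k(t)$. By (\ref{scalar}), $\vartheta_t(x_k')$ is a rational multiple of $\hat F_k/x_k$. It has integer coefficients, one of which is $1$ by Lemma \ref{vertex}, and $\hat F_k$ has coprime coefficients. So the multiple is $\pm1$. After choosing the sign of $x_k'$, and of $F_k$ accordingly, we have $\vartheta_t(x_k')=x_k'$. Theorem \ref{mutate} gives $\vartheta_{t'}=\vartheta_t=\vartheta_{t_0}$, completing the induction.

With these signs, $f=\tilde f=\vartheta_t(f)$ for all $f$ and $t$.
\end{proof}

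Since $\hat F_k=x_kx_k'$, it follows that every exchange polynomial of every seed has non-negative coefficients.

\subsection{Generic, principal and specialised coefficients}

\begin{cor}\label{cases}
Positivity holds for the LP algebra of each of the following seeds.
\begin{enumerate}
\item[\textup{(a)}] $F_k=\sum_{a\in A_k}c_{k,a}x^a$, with independent frozen variables $c_{k,a}$. Here $\{x^a:a\in A_k\}$ is any finite set of at least two monomials in the $x_i$, $i\le n$, $i\ne k$, with no common factor.
\item[\textup{(b)}] $F_k=x_{n+k}\prod_ix_i^{[b_{ik}]_+}+\prod_ix_i^{[-b_{ik}]_+}$, for any $n\times n$ integer matrix $B$ with zero diagonal.
\item[\textup{(c)}] Any seed in which each $F_k$ is a sum of distinct square-free monomials in $x_1,\ldots,x_N$.
\end{enumerate}
\end{cor}

\begin{proof}
The polynomials in (a) and (b) are irreducible, since they have degree one in the frozen variables and their monomials have no common factor. Projection to the frozen exponents maps their Newton polytopes bijectively onto standard simplices, so they are sparse. In (c) the Newton polytopes lie in the unit cube, all of whose lattice points are vertices.
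\end{proof}

\begin{rmk}
Suppose $B$ is totally sign-skew-symmetric. Matrix mutation multiplies the extended exchange matrix on both sides by unimodular matrices, so its columns remain part of a basis of $\ZZ^{2n}$. The exchange binomials of each seed are therefore irreducible and pairwise coprime, and $\hat F_k=F_k$. If $F_j$ involves $x_k$ then $F_k|_{x_j=0}$ is a monomial, and LP mutation is the rule of \cite{FZ}. So (b) includes positivity for all cluster algebras with principal coefficients. Likewise, the graph LP algebras have $F_k=A_k+\sum_{k\to i}x_i$, and their positivity follows from (c) on writing each $A_k$ as a sum of two frozen variables.
\end{rmk}

Quasi-cluster algebras with arbitrary coefficients are obtained in \cite{W} by specialising principal ones. The same procedure is now available for exchange polynomials of any shape.

\begin{cor}\label{special}
In Corollary \ref{cases}\textup{(a)}, substitute arbitrary positive real numbers for the $c_{k,a}$. Then every cluster specialises to a set of free generators of $\RR(x_1,\ldots,x_n)$, and every specialised cluster variable is a Laurent polynomial with non-negative coefficients in every specialised cluster.
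\end{cor}

\begin{proof}
By positivity, no cluster variable or exchange polynomial specialises to zero. So each specialised exchange relation is an invertible birational substitution, and each Laurent expansion specialises term by term.
\end{proof}

The specialised structure need not be the LP algebra of the specialised seed, because LP mutation also removes common factors which appear only for special coefficients. Removing them can destroy positivity, so some hypothesis beyond non-negativity is needed in the Main Theorem.

\begin{exmp}\label{negative}
Let $c$ be frozen, and let $F_1=1+c^3+x_2$ and $F_2=1+c+x_1$. All coefficients equal $1$, but $F_1$ is not sparse. Mutation in direction $1$ removes the factor $1+c$ and gives $F_2'=x_1'+1-c+c^2$. A further mutation in direction $2$ produces
$$\frac{1+c^3+x_2+(1-c+c^2)x_1}{x_1x_2}.$$
\end{exmp}

We do not determine which of the remaining seeds with special coefficients generate positive LP algebras.

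\end{document}
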